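# A Nonperturbative Study of Interacting Bose–Einstein Condensates: Anomalous Dimension $\eta=0$ and the Amplitude of the $1/r$ Law at Finite Temperatures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how the one-particle density matrix $\rho$ of lattice bosons with a contact repulsion approaches the condensate density $n_0$. The results hold for every coupling, filling, and temperature $T>0$ with $n_0>0$. In $d\ge3$ dimensions we prove that $\rho-n_0$ lies between two positive multiples of $r^{2-d}$. The anomalous dimension is therefore exactly zero, in contrast with the renormalization-group value $0.181(4-d)^2$. For $d=3$ we prove that $\rho-n_0=Tn_0/(8\pi n_{\rm s}r)+o(1/r)$, where the superfluid density obeys $n_0^2/n\le n_{\rm s}\le n$. The main tool is a diamagnetic inequality for two replicas, which requires neither reflection positivity nor a small parameter.

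## I. Introduction

In two papers [1,2], Kita applied the functional renormalization group to single-component condensates. The exponent $\eta$ was defined there through $\rho(x)\equiv\langle\psi_0^\dagger\psi_x\rangle$ by

$$\rho(x)\longrightarrow n_0+\frac{C}{r^{d-2+\eta}},\qquad r\equiv|x|\to\infty .\tag{1}$$

Reference [2] reports $\eta=(1/4-\sqrt3/8\pi)\epsilon^2$ for $d=4-\epsilon$ at any $T>0$ with $n_0>0$. Watabe [3] objected that $\eta>0$ conflicts with Bogoliubov's inequality [4] and Josephson's sum rule [5], and that $\eta$ should vanish. However, Bogoliubov's inequality gives only $\eta\le0$. The derivations of the sum rule [5–7] rest on hydrodynamic or perturbative assumptions about the long-wavelength response.

Proofs have been confined to special models. Two-sided bounds are known for the classical XY model [8], and Dario and Wu [9] obtained the asymptotic form for the classical Villain model at low temperatures. Koma [10] showed that $\eta=0$, assuming a power law, for reflection-positive quantum spins; these include hard-core bosons at half filling. Condensation itself has recently been proved for the dilute hard-sphere gas [11]. To our knowledge, Eq. (1) has not been established for an interacting quantum Bose gas.

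Here we treat the contact interaction $g>0$ with a lattice cutoff, i.e., the Bose–Hubbard model, and assume only $n_0>0$. Let $n$ be the density, $\mu$ the chemical potential, and $\varepsilon_k\equiv2\sum_i(1-\cos k_i)$. We will show for every $d\ge3$ that the Fourier transform $n_k$ of $\rho-n_0$ satisfies

$$\frac{n_0}{n}\frac{T}{2\varepsilon_k}-\frac12\le n_k\le\frac{n}{n_0}\frac{T}{\varepsilon_k}+\frac{\varepsilon_k+2gn-\mu}{12T}.\tag{2}$$

The lower bound is Bogoliubov's, and the upper bound is its converse. In real space, there are constants $C_1,C_2>0$ such that for large $r$

$$C_1r^{2-d}\le\rho(x)-n_0\le C_2r^{2-d}.\tag{3}$$

Our main result is that for $d=3$

$$\rho(x)=n_0+\frac{Tn_0}{8\pi n_{\rm s}r}+o\Big(\frac1r\Big),\qquad \frac{n_0^2}{n}\le n_{\rm s}\le n .\tag{4}$$

The superfluid density $n_{\rm s}$ is defined by the limit (8), whose existence is part of the result. Thus Eq. (1) holds with $\eta=0$ and Josephson's amplitude throughout the condensed phase.

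Section II derives the basic inequalities, and Sec. III obtains Eqs. (2) and (3). Section IV shows that weak sources barely change the modulus of the condensate wave function. Section V uses this to evaluate three contributions that add up to Eq. (4). Appendix C confirms that the assumption $n_0>0$ can be met for any $g$ and $T$. Our units are $\hbar=k_{\rm B}=2m=1$, with unit lattice spacing.

## II. Key Quantities and Inequalities

### A. The model

On a periodic lattice of $V=L^d$ sites, let

$$H=\sum_{\langle xy\rangle}(\psi_x^\dagger-\psi_y^\dagger)(\psi_x-\psi_y)+\sum_x\Big[\frac g2\psi_x^{\dagger2}\psi_x^2-\mu\hat n_x-\frac{h_x\psi_x^\dagger+\bar h_x\psi_x}{2}\Big],\tag{5}$$

where $\hat n_x\equiv\psi_x^\dagger\psi_x$, and $\bar h_x=h_x^*$ unless stated otherwise. For uniform $h_x=h>0$ we denote the Gibbs state by $\omega_h$. Its order parameter $\Psi_h\equiv\langle\psi_x\rangle$ increases with $h$.

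We take $L\to\infty$ and then $h\to0$ along sequences on which the correlation functions converge, and put $n_0\equiv\lim\Psi_h^2$. The symbol $\lesssim$ denotes an inequality up to a constant depending only on $d,g,\mu,T$. It is understood for large $L$ with the other parameters fixed.

With $\delta A\equiv A-\langle A\rangle$ and $\beta\equiv1/T$, the static susceptibility is

$$\chi[A]\equiv\int_0^\beta d\tau\,\langle e^{\tau H}\delta A^\dagger e^{-\tau H}\delta A\rangle .\tag{6}$$

It is the square of a Hilbert seminorm. The spectral representation gives [12]

$$0\le\tfrac12\langle\{\delta A^\dagger,\delta A\}\rangle-T\chi[A]\le\min\Big(\frac{c_A}{12T},\frac{\sqrt{c_A\chi[A]}}{2}\Big),\tag{7}$$

where $c_A\equiv\langle[A^\dagger,[H,A]]\rangle\ge0$.

Write $\psi=\sigma+i\phi$ with Hermitian $\sigma$ and $\phi$. Let $\chi_\parallel(k)$ and $\chi_\perp(k)$ be the susceptibilities of their normalized Fourier modes in $\omega_h$. Gauge invariance gives $\chi_\perp(0)=\Psi_h/h$.

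A modulation $h_x=he^{i\theta_x}$ with $\theta_x\propto\cos k\cdot x$ raises the free energy by $n_{\rm s}(h,k)\sum(\nabla\theta)^2$ to second order, where

$$n_{\rm s}(h,k)=\frac{h\Psi_h-h^2\chi_\perp(k)}{2\varepsilon_k},\qquad n_{\rm s}\equiv\lim_{M\to\infty}\lim_{k\to0}n_{\rm s}(Mk^2,k).\tag{8}$$

In this limit the source is weak but still locks the phase.

Appendix A proves two auxiliary facts.

(i) All moments $\langle\hat n_x^p\rangle$ are bounded uniformly in $x$, $L$, and bounded sources.

(ii) Let $h_x$ and $\bar h_x$ be independent complex numbers with positive real parts. Then $\Xi\equiv{\rm Tr}\,e^{-\beta H}\neq0$. Moreover, $\langle\psi_x\rangle$, $\langle\psi_x^\dagger\rangle$, and $\langle\psi_x\psi_y\rangle/\langle\psi_x\rangle$ have nonnegative real parts.

The identity $\langle[\psi_x,H]\rangle=0$ reads, with $\Delta$ the lattice Laplacian,

$$g\langle\hat n_x\psi_x\rangle=(\Delta+\mu)\langle\psi_x\rangle+h_x/2 .\tag{9}$$

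Finally, let $\omega$ be the Gibbs state of $H-W$, where $H$ has the uniform source $h$. Let $\mathcal E$ be the amount by which $\langle H\rangle_\omega-TS(\omega)$ exceeds the free energy of $H$, with $S$ the entropy. The variational principles for $H$ and $H-W$ give

$$0\le\mathcal E\le\langle W\rangle_\omega-\langle W\rangle_{\omega_h}.\tag{10}$$

### B. The two-replica inequality

Take two independent replicas $\psi$ and $\psi'$ with sources $h_x$ and $h_x^*$, where $0\le\arg h_x\le\pi/2$. Define

$$c_1\equiv\frac{\psi+\psi'}{\sqrt2},\qquad c_2\equiv\frac{\psi-\psi'}{\sqrt2\,i}.\tag{11}$$

In the occupation basis of $c_1$ and $c_2$, the off-diagonal part of the total Hamiltonian $\mathbb H$ is

$$-\sum_{j,\langle yz\rangle}c_{jy}^\dagger c_{jz}-\sum_x\Big[\frac g4c_{1x}^{\dagger2}c_{2x}^2+\frac{c_{1x}{\rm Re}\,h_x+c_{2x}{\rm Im}\,h_x}{\sqrt2}\Big]+{\rm H.c.}\tag{12}$$

All its matrix elements are nonpositive because $g>0$. Hence every term in the Dyson series of ${\rm Tr}\,e^{-\beta\mathbb H}$ is nonnegative, and so is every correlation function of $c_j$ and $c_j^\dagger$. This duplication goes back to Ginibre [13] and was applied to the Bose–Hubbard model by Miyao [14].

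We combine it with the argument behind diamagnetism [15,16]. For each bond $b=(y,z)$, let $A_b$ be a real polynomial in the occupation numbers of $c_1$ and $c_2$. Replace

$$c_{1y}^\dagger c_{1z}\to c_{1y}^\dagger e^{-itA_b}c_{1z},\qquad c_{2y}^\dagger c_{2z}\to c_{2y}^\dagger e^{itA_b}c_{2z},$$

and likewise the adjoints. A source term counts as a bond $(*,x)$ to a fictitious site with $\psi_*=\psi_*'^\dagger=h_x/2$; we call it a source bond. The replacement multiplies each term of the series by a phase, so it cannot lower the free energy.

The change of $\mathbb H$ is $-tX$ plus a remainder. By $|e^{ia}-1-ia|\le a^2/2$ and the Schwarz inequality, the remainder lies between $\pm t^2D/2$. Here

$$X=2\,{\rm Im}\sum_b:\!A_bZ_b\!:,\qquad Z_b\equiv\psi_y'^\dagger\psi_z-\psi_z'^\dagger\psi_y,\qquad D=\sum_{b,j}\sum_{w=y,z}c_{jw}^\dagger A_b^2c_{jw}.\tag{13}$$

The colons denote normal order, with $A_b$ first written in normal-ordered form. We obtain

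$$\chi[X]\le\langle D\rangle,\qquad \langle X\rangle_{\omega\otimes\omega_h}^2\le2\mathcal E\,\langle D\rangle_{\omega\otimes\omega_h}.\tag{14}$$

The first inequality says that the free energy has a nonnegative second derivative at $t=0$. For the second, use $\omega\otimes\omega_h$ as a trial state. This gives $t\langle X\rangle\le\mathcal E+t^2\langle D\rangle/2$ for all real $t$.

We may also rotate the two replicas by opposite phases $e^{\pm i\alpha}$. If $|\arg h_x|\le\pi/8$, all $\alpha\in[\pi/8,3\pi/8]$ are allowed. The rotation multiplies both $Z_b$ and $B_x\equiv\psi_x'^\dagger\psi_x$ by $e^{2i\alpha}$. Thus $X$ is a trigonometric polynomial in $\alpha$, and a bound on that interval bounds each coefficient.

The operators $N_x\equiv\hat n_x+\hat n_x'$ and $Q_x\equiv B_x+B_x^\dagger=c_{1x}^\dagger c_{1x}-c_{2x}^\dagger c_{2x}$ are diagonal. Choosing $A_b$ proportional to $1$, $N_x$, $Q_x$, or $:\!Q_xQ_{x'}\!:$ produces the coefficients

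$$\begin{aligned}Y^{(1)}&=Z_b,\qquad Y^{(2)}=\,:\!N_xZ_b\!:,\qquad Y^{(3)}=\,:\!B_xZ_b\!:,\\ Y^{(4)}&=\,:\!(B_x^\dagger B_{x'}+B_{x'}^\dagger B_x)Z_b-B_xB_{x'}Z_b^\dagger\!:.\end{aligned}\tag{15}$$

Let $Y_x$ run over the translates of any one of these. Equation (14) and fact (i) give, for complex $a_x$,

$$\chi\Big[\sum_xa_xY_x\Big]\lesssim\sum_x|a_x|^2,\tag{16}$$

$$\sum_x|\langle Y_x\rangle_{\omega\otimes\omega_h}|^2\lesssim\mathcal E .\tag{17}$$

The constants do not depend on the distances among $x$, $x'$, and $b$.

## III. Calculation of $\eta$

### A. Momentum space

Take $\omega_h$ and real numbers $A_b=a_b$ on the lattice bonds, so that $\langle D\rangle=4n\sum a_b^2$. Then

$$X=2\Psi_h\sum_ba_b(\nabla_b\phi+\nabla_b\phi')+X_2,$$

where $X_2$ contains one fluctuation from each replica. The three parts are orthogonal with respect to Eq. (6), because the replicas are independent. Equation (14) therefore gives $8\Psi_h^2\chi[\sum a_b\nabla_b\phi]\le4n\sum a_b^2$. The rotation $\alpha=\pi/4$ gives the same for $\sigma$. Choosing $a_b=\nabla_b\cos k\cdot x$, we obtain

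$$\chi_\perp(k),\ \chi_\parallel(k)\le\frac{n}{2\Psi_h^2\varepsilon_k}.\tag{18}$$

Source bonds similarly bound both functions at $k=0$, uniformly in $V$ at fixed $h$. That mode is thus negligible in momentum sums.

Bogoliubov's inequality, with $\langle\psi_x^\dagger\psi_y\rangle\le n$, reads

$$\chi_\perp(k)\ge\frac{\Psi_h^2}{2n\varepsilon_k+h\Psi_h}.\tag{19}$$

For $A=\psi_k$ we have $\chi[A]=\chi_\parallel+\chi_\perp$ and $c_A=\varepsilon_k+2gn-\mu$. Equations (7), (18), and (19) now prove Eq. (2).

### B. Lower bounds on anomalous averages

We will need three functions of the state $\omega_h$:

$$P_s\equiv\langle\psi_x\psi_{x+s}\rangle,\qquad u_s\equiv\langle\hat n_x\psi_{x+s}\rangle,\qquad v_s\equiv\langle\psi_{x+s}^\dagger\psi_x^2\rangle .\tag{20}$$

They are nonnegative because $e^{-\beta H}$ has nonnegative matrix elements. We claim that, uniformly in $s$ and $h\le1$,

$$P_s\gtrsim1,\qquad v_s\gtrsim1 .\tag{21}$$

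Put $y=x+s$. The identity $\langle[\psi_x\psi_y,H]\rangle=0$ gives $P_{s'}\lesssim\langle(1+\hat n_x+\hat n_y)\psi_x\psi_y\rangle$ for each neighbor $s'$ of $s$. This average is a sum of nonnegative terms over occupation numbers. The Schwarz inequality and fact (i) then give $P_{s'}\lesssim P_s^{1/2}$.

By Eq. (18), the mean of $P$ over any cube of side $\ell$ is $\Psi_h^2+O(\ell^{1-d/2})$. So every $s$ lies within a bounded distance of a point where $P\ge\Psi_h^2/2$. Iterating $P_s\gtrsim P_{s'}^2$ proves the first claim. The second follows from $v_s-\Psi_hP_0=\sqrt2\langle c_{2y}^\dagger c_{1x}c_{2x}\rangle\ge0$.

### C. Real space

We have $\rho(x)-\Psi_h^2=\langle c_{20}^\dagger c_{2x}\rangle\ge0$. Integrating Eq. (2) against Fejér kernels therefore gives, for large $R$,

$$R^2\lesssim\sum_{|x|\le R}[\rho(x)-n_0]\lesssim R^2 .\tag{22}$$

To pass to individual sites we adapt the reflection argument of Messager and Miracle-Solé [17]. Cut a single system by a mirror symmetry, and let $\psi'$ in Eq. (11) be the mirror image of $\psi$. Sites on the mirror keep their own operators and couple only to $c_1$, with negative sign. A bond crossing the mirror gives the diagonal term $-Q_x$. All off-diagonal elements are again nonpositive. Hence $\rho(x-y)-\rho(x-\bar y)=\langle c_{2x}^\dagger c_{2y}\rangle\ge0$ for $x,y$ on the same side, where $\bar y$ is the image of $y$.

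Coordinate reflections cut our torus in two. The diagonal reflections in the $(1,2)$ plane do so on its double cover, with periods $L(e_1\pm e_2),Le_3,\dots,Le_d$. Appendix B shows that the two tori have the same limiting $\rho$.

Thus $\rho$ does not increase under $x\to x+e_i$ for $x_i\ge0$, or under $x\to x+e_i-e_j$ for $x_i\ge x_j$. Let $|x|_j$ be the sum of the $j$ largest $|x_i|$. These moves generate weak majorization, so

$$\rho(y)\le\rho(x)\quad\text{if }|y|_j\ge|x|_j\text{ for }j=1,\dots,d.\tag{23}$$

In particular this holds when $|y|\ge d|x|$. Thus $\rho(x)$ is at most its mean over the ball of radius $r/d$, which gives the upper bound in Eq. (3). It is at least its mean over the shell $dr\le|y|\le Mr$. For a large constant $M$, Eq. (22) then gives the lower bound.

## IV. Modulus of the Condensate Wave Function

From here on $d=3$. Let $\omega$ be a Gibbs state with sources $h_x$, and put $f_x\equiv\langle\psi_x\rangle_\omega$. We call $\omega$ *admissible* if:

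- $|\arg h_x|\le\pi/8$, and $|h_x|\le1$ stays away from zero as $L\to\infty$;
- $|f_x|$ and $|\langle\psi_x\psi_y\rangle_\omega|$ for $|x-y|\le1$ are at least one third of the lower bounds found above for uniform sources.

Let $\Omega$ be the whole torus or a cube of side at least $\ell\ge1$. Let $\|\cdot\|$ be the root mean square over $x\in\Omega$. We will show for admissible $\omega$ that

$$\mathcal E\lesssim|\Omega|\ell^{-4}\ \text{ and }\ h,|h_x|\lesssim\ell^{-2}\quad\Longrightarrow\quad\big\||f|^2-\Psi_h^2\big\|\lesssim\ell^{-1}.\tag{24}$$

This is a quantitative form of the conservation of the modulus postulated by Patashinskii and Pokrovskii [18].

### A. Clustering

Let $O_x$ be $\psi_x$, $\psi_x^\dagger$, or $\psi_x^2$, and put $\xi_x\equiv O_x/\langle O_x\rangle_\omega$. In Eq. (16) we average over the second replica, which cannot increase $\chi$. That replica is the complex conjugate of $\omega$.

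Then $Y^{(1)}$ becomes $f_yf_z\nabla_b(\psi/f)$. Likewise, $Y^{(3)}$ with $x=y$ and with $x=z$ gives, up to factors of order one,

$$\frac{\psi_y\psi_z}{\langle\psi_y\psi_z\rangle}-\frac{\psi_y^2}{\langle\psi_y^2\rangle},\qquad\frac{\psi_z^2}{\langle\psi_z^2\rangle}-\frac{\psi_y\psi_z}{\langle\psi_y\psi_z\rangle}.$$

Hence $\chi[\sum a_b\nabla_b\xi]\lesssim\sum|a_b|^2$ in all three cases. On source bonds the same operators give $h_x\psi_x$ and $h_x(f_x\psi_x^2-\langle\psi_x^2\rangle\psi_x)$. So the volume average of $\xi$ has $\chi=O(1/V)$.

Choosing $a=\nabla(-\Delta)^{-1}w$, we get $\chi[\sum w_x\xi_x]\lesssim(w,(-\Delta)^{-1}w)$ for finitely supported $w$. The double commutator in Eq. (7) is $\lesssim\sum|w_x|^2$, so equal-time variances obey the same bound.

The Gram matrix of the $\delta\xi_x$ in a cube $\Box_\ell$ of side $\ell$ is thus bounded by a multiple of the Coulomb kernel, whose squared Hilbert–Schmidt norm is $O(\ell^4)$. We conclude that

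$$\chi\Big[\sum_{x\in\Box_\ell}\psi_x\Big]\lesssim\ell^5,\qquad\sum_{x,y\in\Box_\ell}|\langle\delta O_x^\dagger\,\delta O'_y\rangle_\omega|^2\lesssim\ell^4 ,\tag{25}$$

where $O$ and $O'$ are any two of the three operators.

### B. Comparison with the uniform state

Let $\tilde P_s,\tilde u_s,\tilde v_s$ denote the averages (20) in $\omega$; they depend on $x$. Take $b=(y,z)=(x+s,x+s')$ and $x'=x$ in Eq. (15). By Eq. (17), each of the following has norm $\lesssim\ell^{-2}$:

$$\begin{aligned}&f_z-f_y,&&{\rm(a)}\\&\Psi_h(\tilde u_{s'}-\tilde u_s)+u_sf_z-u_{s'}f_y,&&{\rm(b)}\\&P_s\tilde P_{s'}-P_{s'}\tilde P_s,&&{\rm(c)}\\&2(u_s\tilde u_{s'}-u_{s'}\tilde u_s)-(v_s\tilde v_{s'}-v_{s'}\tilde v_s).&&{\rm(d)}\end{aligned}\tag{26}$$

Put $J_s\equiv\tilde u_s-u_sf_{x+s}/\Psi_h$. Lines (a) and (b) give $\|J_{s'}-J_s\|\lesssim\ell^{-2}$. Equation (9) for the two states gives

$$gJ_0=\Delta f_x+\tfrac12(h_x-hf_x/\Psi_h).$$

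Since $g>0$, we have $\|J_0\|\lesssim\ell^{-2}$. Hence $\|J_s\|\lesssim\ell^{-1}$ for $s$ in the cube $\Box_\ell$ centered at the origin.

Next we insert into line (d) the identity

$$u_s\tilde u_{s'}-u_{s'}\tilde u_s=u_s(J_{s'}-J_s)-(u_{s'}-u_s)J_s+u_su_{s'}(f_z-f_y)/\Psi_h .$$

With Eq. (21), this gives

$$\|\tilde v_{s'}/v_{s'}-\tilde v_s/v_s\|\lesssim\ell^{-2}+\ell^{-1}|u_{s'}-u_s| .\tag{27}$$

Join the origin to each $s\in\Box_\ell$ by a shortest lattice path that follows the straight segment. A bond at distance $R$ from the origin lies on a fraction $p_b\lesssim(1+R)^{-2}$ of these paths, so $\sum p_b^2\lesssim1$.

We also have $\sum|\nabla_bu|^2\lesssim1$. This follows from $u_s-n\Psi_h=\langle\delta\hat n_0\,\delta\psi_s\rangle$, the Schwarz inequality, and $\varepsilon_kn_k\lesssim1$. Hence $\sum p_b|\nabla_bu|\lesssim1$.

Let $\simeq$ denote equality up to an error whose norm, averaged over $s\in\Box_\ell$, is $O(\ell^{-1})$. Summing line (c) and Eq. (27) along the paths, and noting $\tilde v_0=\tilde u_0$ and $v_0=u_0$, we find the first step in each of

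$$\frac{\tilde P_0}{P_0}\simeq\frac{\tilde P_s}{P_s}\simeq\frac{f_x^2}{\Psi_h^2},\qquad\frac{f_x}{\Psi_h}\simeq\frac{\tilde v_s}{v_s}\simeq\frac{f_x^*\tilde P_0}{\Psi_hP_0}.$$

The second steps use Eq. (25) in both states, together with $f_{x+s}\simeq f_x$. Thus $f_x\simeq f_x|f_x|^2/\Psi_h^2$. Since $|f_x|\gtrsim1$, this proves Eq. (24).

### C. Uniform sources

Take $\omega=\omega_{h'}$ with $h'<h$, and put $\delta\Psi\equiv\Psi_h-\Psi_{h'}$. Equation (10) gives $\mathcal E\le Vh\,\delta\Psi$. Either $\delta\Psi\le h$, or Eq. (24) applies and gives $\delta\Psi\lesssim(h\,\delta\Psi)^{1/4}$. In both cases

$$\Psi_h-\Psi_{h'}\lesssim h^{1/3},\qquad\mathcal E\lesssim Vh^{4/3}.\tag{28}$$

## V. Calculation of the Amplitude

Let $G_h^\parallel(x)$ and $G_h^\perp(x)$ be the connected equal-time correlations of $\sigma$ and $\phi$. Put $F_h\equiv G_h^\parallel-G_h^\perp=P-\Psi_h^2$, and let the subscript $0$ denote $h\to0$. For $x\ne0$ and any $h$,

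$$\rho-n_0=G_h^\perp+(2G_0^\parallel-G_h^\parallel)+(F_h-F_0).\tag{29}$$

We estimate the three contributions on $|x|\le R$ with the choice $h=R^{-27/10}$.

If a function $w$ has Fourier transform $|\hat w(k)|\lesssim k^{-2}$, then for any $M>1$

$$R^{-2}\sum_{|x|\le R}|w(x)|\lesssim R\int_{|k|\le M/R}|\hat w(k)|\,d^3k+M^{-1/2}.\tag{30}$$

The last term follows from Parseval's identity for $|k|>M/R$. By Eqs. (7) and (18), this estimate applies to $G_h^\parallel$ and $G_h^\perp$.

### A. The transverse contribution

**Dependence on $h$.** For small $k$, let $h$ vary in the window

$$|k|^{11/4}\le h\le|k|^{7/4}.\tag{31}$$

Consider the sources $h_x=h(1+it\cos k\cdot x)$ and $\bar h_x=h(1-it\cos k\cdot x)$. By fact (ii) and Harnack's inequality, the three quantities listed there change in modulus by at most a factor $(1+|t|)/(1-|t|)$. Hence the state is admissible for real $|t|\le1/4$. Also,

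$$\Sigma(t)\equiv V^{-1}\sum_x\langle\psi_x\rangle\langle\psi_x^\dagger\rangle$$

is analytic and bounded for complex $|t|\le1/2$.

For real $t$, Eq. (10) and Eq. (17) for $Y^{(1)}$ give

$$\mathcal E\le h\Big|\sum_x\cos(k\cdot x)\,{\rm Im}f_x\Big|\lesssim h\sqrt{V\mathcal E/\varepsilon_k},$$

so $\mathcal E\lesssim Vh^2/k^2$. Equation (24) with $\ell=(|k|/h)^{1/2}$ then shows $|\Sigma(t)-\Sigma(0)|\lesssim\ell^{-1}$ for real $|t|\le1/4$.

On this interval, a Taylor polynomial of degree $O(\ln\ell)$ approximates $\Sigma$ to within $\ell^{-1}$. Markov's inequality for derivatives of polynomials gives $|\Sigma''(0)|\lesssim\ell^{-1}\ln^4\ell$.

On the other hand, the first-order change of $f_x$ is $ith\chi_\perp\cos k\cdot x$. The free energy per site contains the term $-(th)^2\chi_\perp/4$. Differentiating it in the uniform source at fixed $th$ shows that the mean of $f_x$ changes by $(th)^2\partial_h\chi_\perp/4$. Therefore

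$$\Sigma''(0)=h^2\big(\chi_\perp^2+\Psi_h\partial_h\chi_\perp\big).$$

Dividing by $h^2\Psi_h\chi_\perp^2$ and using Eq. (19), we obtain

$$\Big|\partial_h\frac1{\chi_\perp(k)}-\frac1{\Psi_h}\Big|\lesssim\Big(1+\frac{k^2}h\Big)^2\Big(\frac h{|k|}\Big)^{1/2}\ln^4\frac1{|k|}.\tag{32}$$

The integral of the right-hand side over the window (31) is $O(|k|^{17/8}\ln^4|k|)$. By Eq. (28), $\int dh/\Psi_h$ differs from the increment of $h/\Psi_h$ by $O(|k|^{7/3})$. Throughout the window we thus have

$$\Gamma_h(k)\equiv\frac1{\chi_\perp(k)}-\frac h{\Psi_h}=\Gamma(k)+O(|k|^{2+1/9}),\tag{33}$$

where $\Gamma(k)$ denotes the value at $h=k^2$.

**Dependence on $k$.** Since $\phi-\phi'=\sqrt2\,{\rm Re}\,c_2$, the real-space kernel $\chi_\perp(x)$ is nonnegative. Define

$$\Upsilon_h(k)\equiv\frac{h^2}{\Psi_h^2}\sum_x\chi_\perp(x)(1-\cos k\cdot x)=\frac{\Gamma_h(k)}{1+\Psi_h\Gamma_h(k)/h}.\tag{34}$$

Equation (19) gives $\Upsilon_h(k)\lesssim k^2$. Since $\Upsilon_h^{1/2}$ is subadditive, it is Lipschitz uniformly in $h$ and $L$. Together with fact (ii), this also lets us take $L\to\infty$ for all $h$ and $k$ simultaneously. From $(1-\cos k\cdot x)(1-\cos q\cdot x)\ge0$ we get

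$$\Upsilon_h(k+q)+\Upsilon_h(k-q)\le2\Upsilon_h(k)+2\Upsilon_h(q).\tag{35}$$

Put $\gamma_\tau(k)\equiv\Gamma(\tau k)/\tau^2$, with $k$ in a fixed spherical shell. Equations (33) and (34) at $h=\tau^{9/5}$ give

$$\gamma_\tau(k)=\Upsilon_h(\tau k)/\tau^2+O(\tau^{1/9}).$$

Equation (35) with $q=k$ now implies $\gamma_{2\tau}(k)\le\gamma_\tau(k)+O(\tau^{1/9})$. Along $\tau=2^{-j}$, the sequence is bounded and increases up to summable errors. It therefore converges to some $\gamma(k)$. The Lipschitz bound makes the convergence uniform on shells.

The limit is continuous and obeys Eq. (35) and $\gamma(2k)=4\gamma(k)$. Applying Eq. (35) to the pair $k\pm q$ gives the reverse inequality. So $\gamma$ satisfies the parallelogram law and is a quadratic form [19]. Cubic symmetry makes it isotropic:

$$\Gamma(k)=\kappa k^2+o(k^2).\tag{36}$$

Since $n_{\rm s}(h,k)=\Psi_h^2\Upsilon_h(k)/2\varepsilon_k$, the limit (8) exists and equals $\kappa n_0/2$. Equations (18) and (19) at $h=|k|^{5/2}$ give $n_0^2/n\le n_{\rm s}\le n$.

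Now take $h=R^{-27/10}$. For $1/MR\le|k|\le M/R$ and large $R$, this lies in the window (31), and $h/k^2\to0$. By Eq. (7), $\hat G_h^\perp(k)=T/\kappa\varepsilon_k+o(R^2)$ in that range. Smaller $k$ contribute $O(1/M)$ to Eq. (30). Letting $R\to\infty$ and then $M\to\infty$, we obtain

$$\sum_{0<|x|\le R}\Big|G_h^\perp(x)-\frac{Tn_0}{8\pi n_{\rm s}|x|}\Big|=o(R^2).\tag{37}$$

### B. The longitudinal contribution

Let $h\le R^{-3/2}$, and add a real source $\lambda\ge0$ on a cube $\Box_R$. Put $m(\lambda)\equiv\sum_{x\in\Box_R}f_x$.

While the state is admissible, Eq. (25) gives $m'\lesssim R^5$. By the Schwarz inequality, $f_x$ and $\langle\psi_x\psi_y\rangle$ change at a rate $O(R^{5/2})$. By continuity, the state remains admissible up to a small constant times $R^{-5/2}$.

In this range $\mathcal E\le\lambda[m(\lambda)-m(0)]\lesssim1$. Since $f_x>0$, Eq. (24) with $\Omega=\Box_R$ and $\ell=R^{3/4}$ gives

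$$m(\lambda)-m(0)\lesssim R^{9/4}.\tag{38}$$

We bound $m''$ by an argument known for hyperbolic polynomials [20]. On the cube, shift $h_x\to h_x+az$ and $\bar h_x\to\bar h_x-a'z$ with $0<a,a'\le1$. For nonreal $z$, a global gauge rotation brings all sources into the right half-plane. By fact (ii), all zeros $z_j$ of $\Xi(z)$ are real.

The quartic repulsion makes $\Xi$ an entire function of order at most $4/3$. Hadamard's factorization gives, at $z=0$,

$$|(\ln\Xi)'''|=2\Big|\sum_jz_j^{-3}\Big|\le2\Big(\sum_jz_j^{-2}\Big)^{3/2}=2|(\ln\Xi)''|^{3/2}\lesssim R^{15/2},$$

where the last step is Eq. (25). A cubic form in $(a,a')$ that is bounded on the unit square has bounded coefficients. Setting $(a,a')=(1,-1)$ gives $|m''|\lesssim R^{15/2}$.

Hence $m'(0)\lesssim R^{9/4}/\lambda+\lambda R^{15/2}$. The choice $\lambda=R^{-21/8}$ gives $m'(0)\lesssim R^{39/8}$. By Eq. (7), the variance of $\sum_{\Box_R}\sigma_x$ obeys the same bound. Since $\hat G_h^\parallel\ge0$,

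$$\int_{|k|\le1/R}\hat G_h^\parallel(k)\,d^3k\lesssim R^{-9/8}.$$

We use this with $R/M$ in place of $R$ in Eq. (30). Uniformly in $0\le h\le R^{-3/2}$, we find

$$\sum_{|x|\le R}|G_h^\parallel(x)|=o(R^2).\tag{39}$$

### C. The contribution from removing the source

We apply the second inequality of Eq. (14) to $\omega=\omega_{h'}$ with $h'<h$. On the bonds $b=(y,y+e_i)$ of one direction, choose

$$A_b=\sum_{s\in\Box_\ell}w_s\,(Q_{y-s}-\langle Q\rangle),\qquad w_s=\pm1 .$$

The subtracted constant does not affect $\langle X\rangle$, because $\langle Z_b\rangle=0$ in uniform states.

Equation (25) gives $\langle A_b^2\rangle\lesssim\ell^5$. With fact (i),

$$\langle N_yA_b^2\rangle\le\langle A_b^2\rangle^{1/2}\langle N_y^2A_b^2\rangle^{1/2}\lesssim\ell^{11/2}.$$

Removing one particle changes $A_b$ by at most one, so $\langle D\rangle\lesssim V\ell^{11/2}$.

The coefficient of $e^{4i\alpha}$ in $i\langle X\rangle$ is $V\sum_sw_s(P_s\tilde P_{s+e_i}-P_{s+e_i}\tilde P_s)$. Optimizing the signs and using Eqs. (21) and (28), we obtain

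$$\sum_{s\in\Box_\ell}|\nabla(\tilde P/P)|\lesssim\ell^{11/4}h^{2/3}.$$

Let $\zeta$ be the mean of $\tilde P/P$ over the cube. Poincaré's inequality gives $\sum|\tilde P_s-\zeta P_s|\lesssim\ell^{15/4}h^{2/3}$. For $\ell=MR$ and $h=R^{-27/10}$, this is $O(M^{15/4}R^{39/20})$.

Now let $h'\to0$, so that $\tilde P-\zeta P=(n_0-\zeta\Psi_h^2)+F_0-\zeta F_h$. By Eq. (25), the means of $|F_0|$ and $|F_h|$ over the cube are $O(1/\ell)$. Therefore $|n_0-\zeta\Psi_h^2|\lesssim1/MR+o(1/R)$, and $\zeta\to1$.

Restricting the sum to $|x|\le R$ gives $\sum|F_0-F_h|\lesssim R^2/M+o(R^2)$. Since $M$ is arbitrary,

$$\sum_{|x|\le R}|F_h(x)-F_0(x)|=o(R^2).\tag{40}$$

### D. Sum of the contributions

Inserting Eqs. (37), (39), and (40) into Eq. (29) yields

$$\sum_{0<|x|\le R}\Big|\rho(x)-n_0-\frac{Tn_0}{8\pi n_{\rm s}|x|}\Big|=o(R^2).\tag{41}$$

Each $|\cdot|_j$ in Eq. (23) is a norm lying between $|x|/\sqrt3$ and $\sqrt3|x|$. Fix a small $\delta>0$. Then $\rho(x)$ lies between the means of $\rho$ over the two balls of radius $\delta r/3$ centered at $(1\pm\delta)x$. By Eq. (41), both means equal

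$$n_0+\frac{Tn_0}{8\pi n_{\rm s}r}\,[1+O(\delta)+o(1)].$$

Letting $r\to\infty$ and then $\delta\to0$ proves Eq. (4).

## VI. Summary

Whenever the repulsive Bose–Hubbard model is condensed at $T>0$, its anomalous dimension is $\eta=0$ for all $d\ge3$. For $d=3$ the amplitude in Eq. (1) exists, is isotropic, and equals

$$C=\frac{mk_{\rm B}Tn_0}{4\pi\hbar^2n_{\rm s}}$$

in ordinary units. The positive exponent of Ref. [2] therefore does not describe this gas in three dimensions.

Our argument concerns integer $d$, and we have not located the step responsible in the diagrammatic calculation. The signs in Eq. (12) require an on-site interaction. We have also not shown that $n_{\rm s}$ of Eq. (8) coincides with the stiffness defined by twisted boundary conditions.

## Appendix A: Derivation of Facts (i) and (ii)

### 1. Moments

The spectral representation and $a\ge1-e^{-a}$ give

$$\beta\langle A^\dagger[H,A]\rangle\ge\langle[A^\dagger,A]\rangle .\tag{A1}$$

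Take $A=\psi_x^p$. The interaction contributes $-\beta gp\langle\hat n_x^{p+1}\rangle$ to the left-hand side, plus lower powers. All other terms have degree at most $2p$ in the fields. By Hölder's inequality, $m_p\equiv\max_x\langle\hat n_x^p\rangle$ obeys $m_{p+1}\lesssim1+m_p\le1+m_{p+1}^{p/(p+1)}$, with constants depending on $p$. This proves (i).

### 2. Zeros of the partition function

Divide $\beta$ into Trotter steps of length $\tau$. Put $E(l)\equiv gl(l-1)/2+(2d-\mu)l$. The Bargmann kernel of $e^{-\tau E(\hat n)}$ is $\Phi(z\bar z)$, where

$$\Phi(s)=\sum_{l\ge0}e^{-\tau E(l)}\frac{s^l}{l!}.$$

This function has order zero and, by Laguerre's theorem, only negative zeros [21]. So $\Phi(z\bar z)$ is a product of factors $1+z\bar z/s_j$ with $s_j>0$. None vanishes when the independent variables $z$ and $\bar z$ have positive real parts.

Let $K$ be the exponential of $\tau$ times the adjacency matrix, so that $K_{xy}\ge0$. The Trotter approximation to $\Xi$ is

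$$\exp\Big(\sum_{j,x,y}K_{xy}\frac{\partial^2}{\partial z_{x,j+1}\,\partial\bar z_{y,j}}\Big)\prod_{x,j}\Phi(z_{x,j}\bar z_{x,j}),$$

evaluated at $z_{x,j}=\tau h_x/2$ and $\bar z_{x,j}=\tau\bar h_x/2$.

Consider entire functions, growing more slowly than every Gaussian, that are limits of polynomials with no zeros in the product of right half-planes. Lieb and Sokal [22] showed that this class is preserved by differentiation and by the above operator when $K_{xy}\ge0$. A nonzero member has no zeros in that domain, and its logarithmic derivatives have nonnegative real parts. Derivatives in $\bar z$ and $z$ insert $\psi$ and $\psi^\dagger$.

Since $E(l)\ge(2d+1)l-{\rm const}$, the Trotter sums are dominated termwise by those of a stable ideal gas. They converge locally uniformly in the sources. The limits are positive for positive sources, so Hurwitz's theorem gives (ii).

## Appendix B: Equivalence of the Two Tori

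The inequalities of Sec. II also hold on the double cover. Divide it into two cubes of side $L$. Let $\omega$ be the product of the periodic Gibbs states of these cubes, with the same $h$. The two Hamiltonians differ on $O(L^{d-1})$ bonds, so $\mathcal E/V\to0$ by Eq. (10).

We apply Eq. (17) to source bonds at fixed $h$, and let tildes refer to $\omega$. As $L\to\infty$, the source bond at $x+s$ with $x'=x$ gives

$$\begin{aligned}&\tilde\Psi_h=\Psi_h,&&\tilde u_s-u_s=\tilde n\Psi_h-n\tilde\Psi_h,\\&\Psi_h\tilde P_s=\tilde\Psi_hP_s,&&2(n\tilde u_s-\tilde nu_s)=P_0\tilde v_s-\tilde P_0v_s .\end{aligned}$$

Equation (9) gives $\tilde u_0=u_0$. With Eq. (21), it follows in turn that $n$, $u_s$, $P_s$, and $v_s$ agree in the two states.

Finally, $Y^{(4)}$ with $x'=x+s$ and the source bond at $x$ gives

$$(\tilde u_s+\tilde v_s)\rho(s)-(u_s+v_s)\tilde\rho(s)=P_s\tilde u_s-\tilde P_su_s .$$

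The right-hand side vanishes and $u_s+v_s>0$, so $\tilde\rho=\rho$.

## Appendix C: A Region with $n_0>0$

Equation (18) was derived without assuming condensation. Let $\mu>0$, $\nu\equiv\Psi_h^2/n$, and $I\equiv\int d^dk/(2\pi)^d\varepsilon_k$. Summing Eq. (7) for $A=\psi_k$ gives

$$n(1-\nu)\le\frac{TI}\nu+\frac12\sqrt{\frac{1+2gnI}\nu}+o(1)$$

as $L\to\infty$, uniformly for $h$ in compact subsets of $(0,\infty)$. Also, $c_A\ge0$ at $k=0$ gives $n\ge\mu/2g$. For large $\mu$, the value $\nu=1/2$ is therefore excluded.

Put $w\equiv\langle\psi_x^{\dagger2}\psi_x^2\rangle\ge n^2-n$. Equation (9) gives $h/2\le g\sqrt{nw}$, so $w\to\infty$ as $h\to\infty$. Equation (A1) with $A=\psi_x$ gives

$$gw\le\mu n+T+h\Psi_h/2\le\mu n+T+gn\sqrt{\nu w}.$$

Since $n\le\sqrt w+1$, it follows that $\nu\to1$ as $h\to\infty$, uniformly in $L$. Continuity in $h$ at finite $L$ then keeps $\nu$ above $1/2$. Hence $n_0\ge n/2>0$ for any $g,T>0$ and sufficiently large $\mu$.
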